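\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Holonomy and global regularity of sublaplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P=\sum_jX_j^\dagger X_j$ be a sublaplacian on a closed manifold, whose vector fields have a single Sussmann orbit. We characterize global hypoellipticity of $P$ when the set where H\"ormander's condition fails is thin, for instance when its Minkowski dimension is less than the rank of the system plus one. The holonomy along diffusion paths trapped in this set defines an exponent $\gamma\in(0,\infty]$. The solution operator preserves the H\"older classes of order less than $\gamma$, while a generic smooth datum has a solution in no H\"older class of order greater than $\gamma$. Hence global hypoellipticity, exact regularity and the condition $\gamma=\infty$ are equivalent. When the set is a characteristic submanifold whose tangent spaces are spanned by the $X_j$, they hold if and only if all eigenvalues of the linear holonomy group have modulus one. This extends Christ's irregularity theorem for real operators to every dimension and codimension, and provides its converse.
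\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The global regularity problem for sublaplacians}
This paper gives a necessary and sufficient condition for global $C^\infty$ regularity in a large class of degenerate elliptic operators. These are the sublaplacians
\[
P=\sum_{j=1}^kX_j^\dagger X_j
\]
on a closed connected manifold $M$, where the $X_j$ are smooth real vector fields and adjoints refer to a smooth positive measure. The operator is \emph{globally hypoelliptic} if every distribution $u$ with $Pu\in C^\infty(M)$ is smooth. By H\"ormander's theorem \cite{Ho}, the only difficulty comes from the \emph{degeneration locus} $Z_0$, where the $X_j$ and their iterated brackets fail to span.

Characterizing global hypoellipticity is an old open problem (see \cite{HP}). Answers are known in the presence of symmetry, as in \cite{AFR}. Omori and Kobayashi \cite{OK} proved a Poincar\'e inequality when the $X_j$ have a single Sussmann orbit, and conjectured that this condition implies global hypoellipticity. It does produce a solution operator $P^{-1}$ on square-integrable functions of zero average. One calls $P$ \emph{exactly regular} if $P^{-1}$ preserves each Sobolev space $H^s$, $s\in\mathbb N$.

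Dall'Ara \cite{Da26} recently showed by scaling that the natural sublaplacians on boundaries of worm domains are not exactly regular. An argument of this kind leaves open the possibility that $P^{-1}$ loses many derivatives and still preserves $C^\infty$. Christ excluded that possibility for the $\bar\partial$-Neumann problem on worms \cite{Ch96} and for some real operators on surfaces \cite{Ch95}, and \cite{Da26} asks for a general setting for Christ's result. We provide one for sublaplacians.

\subsection{Informal presentation of results}
Run the diffusion generated by $-P$, and keep only the paths that remain in $Z_0$. Along such a path, the linearized flow induces a map $H_t$ between the spaces of directions transversal to the $X_j$, which we call the holonomy. Remaining in $Z_0$ for a long time is exponentially unlikely, but $H_t$ may grow exponentially. The \emph{critical exponent} $\gamma$ is the supremum of the $p$ for which the $p$-th moment of $H_t$ over these paths decays exponentially.

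Our main result, Theorem \ref{thm:main}, assumes a single Sussmann orbit and a \emph{thin} locus $Z_0$. It is enough, for example, that the $X_j$ have rank at least $r$ on $Z_0$ and that $Z_0$ have upper Minkowski dimension less than $r+1$. No smoothness or symmetry of $Z_0$ is needed. The conclusions are the following.
\begin{itemize}
\item The number $\gamma$ is positive, and $P^{-1}$ preserves the H\"older class $C^q$ for $q<\gamma$.
\item For $p>\gamma$, there are $C^\infty$ data whose solution is not in $C^p$.
\item $P$ is globally hypoelliptic if and only if it is exactly regular, and this happens if and only if $\gamma=\infty$.
\end{itemize}
So in this class $P^{-1}$ either loses no derivatives or loses infinitely many.

When $Z_0$ is a characteristic submanifold whose tangent spaces are spanned by the $X_j$, the condition becomes algebraic. By Theorem \ref{thm:hol}, $P$ is globally hypoelliptic exactly when all eigenvalues of the linear holonomy group lie on the unit circle. In particular, the conjecture of Omori and Kobayashi is false, and we determine the thin loci for which its conclusion holds.

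The main work is the second item. We show that a finite difference of the solution is, up to a small error, an average of finite differences of the datum, carried along by the linearized flow. This average is taken against a \emph{positive} measure. If smooth data gave solutions of class $C^p$ for some $p>\gamma$, a projection of this measure would have a little Besov regularity over a long range of scales. But the paths that remain in $Z_0$ put too much of its mass on a set of small dimension.

\subsection{Motivations and antecedents}
The link between winding and irregularity goes back to Barrett \cite{Ba}. Boas and Straube \cite{BS} proved regularity of the $\bar\partial$-Neumann problem when the points of infinite type lie in a suitable submanifold without winding. Christ's operators in \cite{Ch95} are elliptic off a segment in a surface and carry a potential making them invertible. They already come very close to refuting the conjecture of \cite{OK}. His proof uses a priori estimates at all Sobolev exponents outside a discrete set, obtained from a Mellin analysis of a model problem. We use neither, which is what allows higher codimension, nonabelian holonomy and nonsmooth loci. Christ also remarked that he knew no globally regular operator of his type that is not exactly regular. By Theorem \ref{thm:main}, none exists among our sublaplacians with thin locus. Our thinness condition weakens the sufficient condition for regularity in \cite{Da24}.

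Several tools are borrowed from probability. Deducing smoothness from a comparison between killing and growth of derivatives is classical \cite{Fr}, and the positive half of our theorem is in that tradition. Moment Lyapunov exponents come from \cite{Ar}. Correcting derivatives by a Girsanov transformation is the idea of Krylov's quasiderivatives \cite{Kr}. Extracting regularity of a law from one short Gaussian step is due to Fournier--Printems \cite{FP} and Debussche--Romito \cite{DR}. As far as we know, the irregularity argument of Section \ref{sec:irr} is new.

\subsection{Contents of the paper}
Section \ref{sec:exp} defines $\gamma$ and states the main theorem. Section \ref{sec:transport} establishes the transport formula for finite differences and deduces the positive results. Section \ref{sec:irr} proves irregularity. Section \ref{sec:sub} treats characteristic submanifolds and ends with the questions left open.

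\section{The critical exponent}\label{sec:exp}

\subsection{Setup}
We fix the following throughout:
\begin{itemize}
\item A closed connected manifold $M$ of dimension $n$, with an auxiliary Riemannian metric and an embedding in some $\R^D$.
\item Smooth real vector fields $X_1,\dots,X_k$ with a single Sussmann orbit. This means that any two points are joined by a finite chain of their integral curves.
\item A smooth positive probability measure $\mu$.
\end{itemize}
Then
\[
P=-\sum_{j}X_j^2-X_0,\qquad X_0=\sum_j(\operatorname{div}_\mu X_j)X_j .
\]
The inequality $\sum_j\|X_jg\|_{L^2}^2\ge c\|g-\int g\,d\mu\|_{L^2}^2$ holds \cite{OK}. Consequently, for $f\in L^2$ of zero average, $Pu=f$ has a unique zero-average solution $u=P^{-1}f$ of finite energy, and $P^{-1}$ is bounded on $L^2$ \cite[Section 2]{Da26}.

H\"older exponents are always positive and nonintegral, and $\|\cdot\|_q$ is the norm of $C^q(M)$. We use two local results, valid on $M\setminus Z_0$. First, if $V$ is smooth and real and $(P+V)u\in H^s_{\rm loc}$, then $u\in H^s_{\rm loc}$, with the corresponding estimate \cite{Ho}. Second, if $u\in L^2$ and $Pu\in C^q_{\rm loc}$, then $u\in C^q_{\rm loc}$ \cite{RS}.

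\subsection{Thin sets}
Let $\cH_z$ be the span of $X_1(z),\dots,X_k(z)$. For a compact set $Z\subseteq Z_0$ we form, following \cite{Da24}, the compact sets $Z^{(0)}=Z$ and
\[
Z^{(i+1)}=\{z\in Z^{(i)}: X_jf(z)=0\text{ for all $j$ and all $f\in C^\infty(M)$ vanishing on }Z^{(i)}\}.
\]
Write $\overline{\dim}$ for upper Minkowski dimension. Let $\dim_zY$ be the infimum of $\overline{\dim}(Y\cap U)$ over the neighborhoods $U$ of $z$.

\begin{dfn}[Thin sets]
A compact set $Z\subseteq Z_0$ is thin if one of the sets $Y=Z^{(i)}$ satisfies
\[
\dim_zY<\dim\cH_z+1\qquad\forall z\in Y.
\]
\end{dfn}

This holds if some $Z^{(i)}$ is empty, which is the condition of \cite{Da24}. It holds if $Z$ is a submanifold with $T_zZ=\cH_z$. For a distribution of corank one, such as the complex tangent bundle of a real hypersurface, it holds whenever $\overline{\dim}\,Z<n$.

From now on $Z$ is thin and $Y$ is as in the definition. Note that $Z\ne M$, since $\dim\cH_z<n$ on $Z_0$. Put
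\[
Y^*=\{z\in Y:\dim\cH_z\le\dim_zY\}.
\]
The function $\dim\cH_z$ is lower semicontinuous and $\dim_zY$ is upper semicontinuous. Hence $Y^*$ is compact, and $\dim\cH_z=\lfloor\dim_zY\rfloor$ is locally constant on $Y^*$.

\subsection{The diffusion and its holonomy}
Let $\phi_t$ be the stochastic flow of the Stratonovich equation
\[
dz_t=\sqrt2\sum_jX_j(z_t)\circ dB^j_t+X_0(z_t)\,dt,
\]
whose generator is $-P$. When the starting point $z$ is understood, we write $z_t=\phi_t(z)$ and $J_t=d\phi_t(z)$. Let $\tau=\inf\{t\ge0:z_t\notin Z\}$.

Solutions of such equations are smooth in the starting point and in any smooth parameters. Their $C^j$ norms have moments of all orders, uniformly for bounded times \cite{Ku}. The symbol $\cA$ denotes a random variable $\ge1$, changing from line to line, each of whose moments is bounded independently of the points, vectors and small scales under discussion.

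\begin{lem}[Trapped paths]\label{lem:trap}
Let $z\in Z$ and $t>0$. Almost surely on the event $\{\tau\ge t\}$, we have $z_s\in Y^*$ for all $s\le t$, and $J_t\cH_z\subseteq\cH_{z_t}$.
\end{lem}

\begin{proof}
Suppose that the path stays in $Z^{(i)}$ up to time $t$, and that $f$ vanishes on $Z^{(i)}$. The quadratic variation $2\int_0^t\sum_j(X_jf)^2(z_s)\,ds$ of $f(z_s)$ is then zero. Using a countable $C^1$-dense family of such $f$, we see that the path stays in $Z^{(i+1)}$ almost surely. So it stays in $Y$.

The range of the Malliavin matrix of $z_t$ is
\[
S_t=\operatorname{span}\{J_tJ_s^{-1}X_j(z_s): 0\le s\le t,\ 1\le j\le k\}.
\]
We use the Bouleau--Hirsch theorem \cite{BH}: the law of a Malliavin differentiable random vector, restricted to the event where its Malliavin matrix is invertible, is absolutely continuous. Let $U$ belong to a countable base of $M$, and let $d>\overline{\dim}(Y\cap U)$ be an integer. For every rational linear map $L:\R^D\to\R^d$, the set $L(Y\cap U)$ is null. Hence $L(S_t)\ne\R^d$ for all such $L$, almost surely on $\{z_t\in Y\cap U\}$. That is, $\dim S_t<d$ there.

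Since $\cH_{z_t}\subseteq S_t$, we obtain, almost surely on $\{z_t\in Y\}$,
\[
\dim\cH_{z_t}\le\dim S_t\le\dim_{z_t}Y<\dim\cH_{z_t}+1.
\]
Thus $z_t\in Y^*$ and $\cH_{z_t}=S_t\supseteq J_t\cH_z$. The same applies at all rational times $s\in(0,t)$, and $Y^*$ is closed.
\end{proof}

On $\{\tau\ge t\}$, therefore, $J_t$ induces the \emph{holonomy}
\[
H_t:T_zM/\cH_z\longrightarrow T_{z_t}M/\cH_{z_t}.
\]
We give the quotients their quotient norms. By the Markov property,
\[
m_p(t)=\sup_{z\in Z}\E_z\big[\|H_t\|^p;\ \tau\ge t\big]\qquad(p\ge0)
\]
is submultiplicative in $t$.

\begin{dfn}[Critical exponent]
Let $\Lambda(p)=\lim_{t\to\infty}t^{-1}\log m_p(t)\in[-\infty,\infty)$. The critical exponent of $Z$ is $\gamma=\sup\{p\ge0:\Lambda(p)<0\}$.
\end{dfn}

If $Z$ is empty, we set $\Lambda=-\infty$ and $\gamma=\infty$. Neither $\Lambda$ nor $\gamma$ depends on the auxiliary metric.

\begin{lem}\label{lem:gamma}
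We have $\gamma>0$. Moreover $\Lambda(p)<0$ for $0\le p<\gamma$, and $\Lambda(p)>0$ for $p>\gamma$. If $p>\gamma$, there are arbitrarily large $R$, with corresponding $z_0\in Z$ and unit vectors $v_0\in T_{z_0}M$, such that
\begin{equation}\label{eq:lower}
\int_0^\infty\Pb_{z_0}\big(\tau\ge t,\ \dist(J_tv_0,\cH_{z_t})\ge R\big)\,dt\ge R^{-p}.
\end{equation}
\end{lem}

\begin{proof}
There is a single orbit, and $X_0$ is a combination of the $X_j$. So the support theorem \cite{SV} gives $\Pb_z(z_1\notin Z)>0$ for every $z$. This function is lower semicontinuous, hence $\Lambda(0)<0$. By H\"older's inequality $\Lambda$ is convex, and the first assertions follow.

Suppose that \eqref{eq:lower} fails for all large $R$ and all $(z_0,v_0)$. Take $\gamma<p'<p$. Summing over dyadic $R$ and over an orthonormal basis, and using $\Lambda(0)<0$ for the small values, we get
\[
\sup_{z\in Z}\int_0^\infty\E_z\big[\|H_s\|^{p'};\ \tau\ge s\big]\,ds<\infty.
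\]
By the Markov property, the integrand at time $t+1$ is at most a constant times its integral over $[t,t+1]$. So $m_{p'}$ is bounded, which contradicts $\Lambda(p')>0$.
\end{proof}

\subsection{Statement of the main theorem}

\begin{thm}[Sharp regularity]\label{thm:main}
Let $Z$ be a thin set that is open and closed in $Z_0$, and let $\gamma$ be its critical exponent.
\begin{itemize}
\item[(i)] For $f$ in a residual subset of the smooth functions of zero average, $P^{-1}f$ belongs to no $C^p(M)$ with $p>\gamma$.
\item[(ii)] If $Z=Z_0$ and $q<\gamma$, then $P^{-1}$ is bounded on the zero-average functions in $C^q(M)$.
\item[(iii)] If $Z=Z_0$, the following are equivalent:
\begin{itemize}
\item[(a)] $P$ is globally hypoelliptic;
\item[(b)] $P^{-1}f$ is smooth for every smooth $f$ of zero average;
\item[(c)] $P$ is exactly regular;
\item[(d)] $\gamma=\infty$.
\end{itemize}
\end{itemize}
\end{thm}

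Part (i) makes no assumption on the rest of the degeneration locus. In (iii), each of (a) and (c) implies (b), and (b) implies (d) by (i). The remaining implications and (ii) are proved in Section \ref{sec:reg}, and (i) is proved in Section \ref{sec:irr}.

\section{The transport argument}\label{sec:transport}

\subsection{Finite differences along curves}
Fix an integer $N$ such that all H\"older exponents in use are at most $N-1$. Let $\psi$ be the signed measure on $\{-N,\dots,N\}$ with $\int e^{ia\theta}d\psi(\theta)=(1-\cos a)^N$. It annihilates polynomials of degree less than $2N$. For $v\in T_zM$ set
\[
D_vg(z)=\int g(\exp_z\theta v)\,d\psi(\theta),\qquad [g]_q=\sup_{z,\,v\ne0}|v|^{-q}|D_vg(z)|.
\]
Taylor's formula gives $[g]_q\le C\|g\|_q$. We also put
\[
\kappa=\kappa(q)=\tfrac12\min(q,1),\qquad \rho=\rho(q)=\frac{q\kappa}{q+\kappa}.
\]
The function $\rho$ is increasing and $\rho\le\kappa$. Since $\min(a,1)\le a^{q/(q+\kappa)}$, we have
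\begin{equation}\label{eq:min}
\min(|v|^{q+\kappa}h^{-q},1)\le h^\rho(|v|/h)^q\qquad(h>0).
\end{equation}

\begin{lem}[Changing the curve]\label{lem:curve}
Let $0<h\le1\le A$, $|v|\le Ah$ and $w_0\in[0,1]$. Suppose that $\mathbf c:[-N,N]\to M$ and $\mathbf w:[-N,N]\to\R$ satisfy
\[
|\mathbf c(\theta)-\exp_z\theta v|\le Ah^{3/2},\qquad|\mathbf w(\theta)-w_0|\le Ah^{1/2},\qquad
|\mathbf c^{(j)}|+|\mathbf w^{(j)}|\le Ah^{j/2}
\]
for $1\le j\le2N$. Then
\[
\Big|\int\mathbf w\,g(\mathbf c)\,d\psi-w_0D_vg(z)\Big|\le CA^Ch^{q+\kappa}\|g\|_q .
\]
\end{lem}

\begin{proof}
Extend $g$ to $\R^D$ and write $g=Q+g_1$, where $Q$ is its Taylor polynomial at $z$ of degree $\lfloor q\rfloor$. The derivatives of order $2N$ of $\mathbf wQ(\mathbf c)$ and of $Q(\exp_z\theta v)$ are $O(A^Ch^N\|g\|_q)$. So the integrals of these functions against $\psi$ obey the same bound.

Both curves remain within $CAh$ of $z$. On that ball $|g_1|\le C(Ah)^q\|g\|_q$, and the H\"older seminorm of $g_1$ of order $2\kappa$ is at most $C(Ah)^{q-2\kappa}\|g\|_q$. Replacing $\mathbf w$ by $w_0$ and $\mathbf c$ by the geodesic therefore costs at most $CA^C(h^{q+1/2}+h^{q-2\kappa+3\kappa})\|g\|_q$.
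\end{proof}

One consequence is that
\begin{equation}\label{eq:norm}
\|g\|_q\le C([g]_q+\|g\|_\infty)\qquad\forall g\in C^q(M).
\end{equation}
Indeed, in a chart the H\"older norm is characterized by differences of order $2N$ along straight lines \cite{Tr}. Apply Lemma \ref{lem:curve} with $\mathbf c$ a straight line and $\mathbf w$ a cut-off, and with an exponent $q_0<q$ such that $q_0+\kappa(q_0)\ge q$. This gives $\|g\|_q\le C([g]_q+\|g\|_{q_0})$, and the last term is absorbed by interpolation.

\subsection{Transport I: one step}
Let $V\ge0$ be smooth, and set
\[
W_t=W_t(z)=\exp\Big(-\int_0^tV(z_s)\,ds\Big),\qquad K_tg(z)=\E_z[W_t\,g(z_t)].
\]
The semigroup $K_t$ preserves $C^\infty$ and has generator $-(P+V)$. It is bounded on each $C^q$, uniformly for bounded $t$. Let $\pi$ be an endomorphism of $TM$ of the form
\begin{equation}\label{eq:pi}
\pi v=v-\sum_j\beta_j(v)X_j,
\end{equation}
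where the $\beta_j$ are smooth one-forms. The next lemma says that the components along the $X_j$ can be discarded at a small cost.

\begin{lem}[One step]\label{lem:step}
Let $T\ge1$. For $0<|v|\le1$ and $|v|\le\sigma\le T$,
\[
\big|D_vK_\sigma g(z)-\E_z\big[W_\sigma D_{\pi J_\sigma v}g(z_\sigma)\big]\big|\le C|v|^{q+\kappa}\|g\|_q .
\]
\end{lem}

\begin{proof}
Put $h=|v|$ and $s=\sigma-h$, and let $\widetilde B_t=h^{-1/2}(B_{s+ht}-B_s)$. For $z'\in M$, $a\in\R^k$ and $e\in[0,1]$, solve
\[
d\xi_t=\sqrt2\,e\sum_jX_j(\xi_t)\circ d\widetilde B^j_t+\Big(e^2X_0+\sum_ja_jX_j\Big)(\xi_t)\,dt,\qquad\xi_0=z',
\]
and set $F_e(z',a)=\xi_1$. For $e=\sqrt h$, set also
\[
\omega(z',a)=\exp\Big(-h\int_0^1V(\xi_t)\,dt\Big),\qquad
\mathcal E(a)=\exp\Big(-\frac{a\cdot\widetilde B_1}{\sqrt{2h}}-\frac{|a|^2}{4h}\Big).
\]
For $|a|\le N$, the derivatives of $F_e$ in $(z',a,e)$ and those of $\omega$ in $(z',a)$ are $O(\cA)$. Moreover $F_0(\cdot,a)$ is the time-one flow of $\sum a_jX_j$. By the Cameron--Martin formula, for every $a$,
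\[
K_hg(z')=\E\big[\mathcal E(a)\,\omega(z',a)\,g(F_{\sqrt h}(z',a))\big].
\]

Let $b=(-\beta_j(J_sv))_j$ if this vector has length at most $\sqrt h$, and let $b=0$ otherwise. Then $|b|\le\min(\cA h,\sqrt h)$, and $b$ is determined by the past up to time $s$. Conditioning on this past and taking $a=\theta b$ gives
\[
K_\sigma g(\exp_z\theta v)=\E[\mathbf w(\theta)g(\mathbf c(\theta))],
\]
where $\mathbf c_0(\theta)=\phi_s(\exp_z\theta v)$ and
\[
\mathbf c(\theta)=F_{\sqrt h}(\mathbf c_0(\theta),\theta b),\qquad
\mathbf w(\theta)=W_s(\exp_z\theta v)\,\omega(\mathbf c_0(\theta),\theta b)\,\mathcal E(\theta b).
\]
We have $\mathbf c(0)=z_\sigma$ and $\mathbf w(0)=W_\sigma$. Also $|\mathbf c^{(j)}|\le\cA h^j$ and $|\mathbf w^{(j)}|\le\cA h^{j/2}$ for $1\le j\le 2N$. For the second bound, note that $|b|/\sqrt h\le\min(\cA\sqrt h,1)$ and that $e^{N|\widetilde B_1|}$ has all moments.

Finally,
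\[
\mathbf c'(0)=J_\sigma v+\sum_jb_jX_j(z_s)+O(\cA h^{3/2})=\pi J_\sigma v+O(\cA h^{3/2}).
\]
The last equality follows from $|z_\sigma-z_s|\le\cA\sqrt h$ and $|J_\sigma v-J_sv|\le\cA h^{3/2}$. It persists on the event where $b$ was truncated, because there $\cA\sqrt h\ge1$. Now apply Lemma \ref{lem:curve} at $(z_\sigma,\pi J_\sigma v)$, with $A=\cA$, and take expectations.
\end{proof}

\subsection{Transport II: killing away from $Z$}\label{sec:kill}
Call a chart $U$, with coordinates $(x,y)\in\R^r\times\R^{n-r}$ and $r<n$, \emph{adapted} if:
\begin{itemize}
\item $\dim\cH_z=r$ on $Y^*\cap U$, and $\overline{\dim}(Y\cap U)<r+1$;
\item some $r$ of the $X_j$ have linearly independent $x$-components throughout $U$.
\end{itemize}
Every point of $Y^*$ lies in an adapted chart. Let $\pi^U$ be the projection onto $\{dx=0\}$ along the span of those $r$ fields. A partition of unity yields a global $\pi$ of the form \eqref{eq:pi} such that
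\begin{equation}\label{eq:kills}
\pi\cH_z=0\qquad\forall z\in Y^*.
\end{equation}
We may arrange that $\pi=\pi^U$ near a prescribed compact subset of one adapted chart $U$. Fix such a $\pi$.

\begin{lem}[Choice of the potential]\label{lem:V}
Let $q<\gamma$. There are $T\ge1$ and a smooth $V\ge0$, vanishing near $Z$, such that
\[
\E_z[W_T]\le\tfrac12,\qquad\E_z\big[W_T\|\pi J_T\|^q\big]\le\tfrac12\qquad\forall z\in M.
\]
For this $V$, the norm of $K_t$ on $C^q$ decays exponentially. Hence $G=\int_0^\infty K_t\,dt$ is bounded on $C^q$ and on $C^0$, and $(P+V)G=I$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:trap} and \eqref{eq:kills}, $\|\pi J_T\|\le C\|H_T\|$ on $\{\tau\ge T\}$, with $C$ independent of $T$. Choose $T$ so that $m_0(T)+C^qm_q(T)<1/2$. Take smooth $V_i\ge0$, supported in $M\setminus Z$, that increase to $+\infty$ on that set. The continuous functions $z\mapsto\E_z[W_T(1+\|\pi J_T\|^q)]$ then decrease to
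\[
\E_z\big[1+\|\pi J_T\|^q;\ \tau\ge T\big]<\tfrac12.
\]
By compactness, one of them is less than $1/2$ everywhere. This defines $V$.

Apply Lemma \ref{lem:step} with an exponent $q_0<q$ such that $q_0+\kappa(q_0)\ge q$, and use the supremum norm when $|v|>1$. We get $[K_Tg]_q\le\frac12[g]_q+C\|g\|_{q_0}$. Interpolation and \eqref{eq:norm} turn this into
\[
[K_Tg]_q\le\tfrac34[g]_q+C\|g\|_\infty.
\]
Since $\|K_Tg\|_\infty\le\frac12\|g\|_\infty$, iteration gives the exponential decay.
\end{proof}

\subsection{Transport III: iteration}
Keep $q,T,V$ as in Lemma \ref{lem:V}. Given $v_0\in T_{z_0}M$, define
\[
v_t=\pi J_tJ_{iT}^{-1}v_{iT}\qquad\text{for } iT<t\le(i+1)T,\quad i=0,1,\dots
\]
The vector $v_t$ depends linearly on $v_0$. By Lemma \ref{lem:trap}, $v_t\equiv J_tv_0$ modulo $\cH_{z_t}$, almost surely on $\{\tau\ge t\}$. Define a positive measure $\mathbf m$ on $TM$ by
\[
\int F\,d\mathbf m=\int_0^\infty\E_{z_0}[W_tF(z_t,v_t)]\,dt .
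\]
Lemma \ref{lem:V} gives
\begin{equation}\label{eq:moment}
\E\big[W_{iT}|v_{iT}|^q\big]\le2^{-i}|v_0|^q,\qquad\int|v|^q\,d\mathbf m\le C|v_0|^q .
\end{equation}

\begin{prp}[Transport formula]\label{prp:transport}
Let $0<h\le1$, and suppose that $\|f\|_\infty\le1$ and $\|f\|_q\le h^{-q}$. Then, for $|v_0|=1$ and $\lambda>0$,
\[
\Big|D_{\lambda v_0}Gf(z_0)-\int D_{\lambda v}f(z)\,d\mathbf m(z,v)\Big|\le Ch^\rho(\lambda/h)^q .
\]
\end{prp}

\begin{proof}
The function $u=Gf$ satisfies $\|u\|_\infty\le C$, $\|u\|_q\le Ch^{-q}$ and $u=\int_0^TK_\sigma f\,d\sigma+K_Tu$. By Lemma \ref{lem:step}, for every $(z,v)$,
\[
D_vu(z)=\int_0^T\E_z\big[W_\sigma D_{\pi J_\sigma v}f(z_\sigma)\big]\,d\sigma+\E_z\big[W_TD_{\pi J_Tv}u(z_T)\big]+e(z,v),
\]
where $|e(z,v)|\le C\min(|v|^{q+\kappa}h^{-q},1)$. Here the times $\sigma<|v|\le1$ contribute $O(|v|^{q+1}h^{-q})$, and the bound by a constant follows from the supremum norms. Iterate this identity, starting at $(z_0,\lambda v_0)$. The term containing $u$ tends to zero, since $\E[W_{iT}]\le2^{-i}$. The errors are summed by \eqref{eq:min} and \eqref{eq:moment}.
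\end{proof}

\subsection{Regularity below the critical exponent}\label{sec:reg}
Assume that $Z=Z_0$. Let $q<\gamma$, and take $V$ from Lemma \ref{lem:V}.

We first record a uniqueness statement. Suppose that a distribution $w$ is continuous for the $C^q$ norm and that $(P+V)w=0$. For smooth $g$, the quantity $\langle w,K_tg\rangle$ is constant in $t$ and tends to zero. Hence $w=0$.

If $f\in C^q$ has zero average and $u=P^{-1}f$, then $Vu\in C^q$, because $V$ is supported in $M\setminus Z_0$. By uniqueness,
\begin{equation}\label{eq:resolvent}
u=G(f+Vu).
\end{equation}
So $u\in C^q$, and the closed graph theorem gives Theorem \ref{thm:main}(ii).

Now let $\gamma=\infty$. If $u$ is a distribution with $Pu=f$ smooth, take any $q$ larger than the order of $u$. Then $Vu$ is smooth and \eqref{eq:resolvent} holds again. So $u\in C^q$, and (a) follows.

For (c), note that $G$ is symmetric, so it is bounded on $L^1$ as well as on $C^q$. Let $\Delta_i$ be Littlewood--Paley projections on $M$. The operator $\Delta_iG\Delta_l$ has norm $O(1)$ on $L^1$, and norm $O(2^{-q(i-l)_+})$ on $L^\infty$. Its norm on $L^2$ is therefore $O(2^{-q(i-l)_+/2})$. By Schur's test, $G$ is bounded on $H^s$ for $0<s<q/2$. If $f\in H^s$ and $u=P^{-1}f$, then $Vu\in H^s$, and \eqref{eq:resolvent} gives $u\in H^s$. Since $q$ is arbitrary, (c) follows.

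\section{Failure of regularity above the critical exponent}\label{sec:irr}

We prove Theorem \ref{thm:main}(i). Fix $p>\gamma$, and assume for a contradiction that $P^{-1}f\in C^p$ for all smooth $f$ of zero average.

\subsection{A loss of derivatives independent of the potential}

\begin{lem}\label{lem:loss}
There is an integer $\ell\ge p$ with the following property. For every choice of $\pi,q,T,V$ as in Section \ref{sec:kill}, there is a constant $C$ such that
\[
|D_vGf(z)|\le C|v|^p\|f\|_{C^\ell}\qquad\forall f\in C^\infty(M),\ z\in Z,\ v\in T_zM.
\]
\end{lem}

\begin{proof}
The closed graph theorem gives an integer $\ell_0\ge p$ with $\|P^{-1}f\|_p\le C\|f\|_{C^{\ell_0}}$. Let $\chi_0$ be a cut-off, equal to $1$ near $Z$, whose support misses $Z_0\setminus Z$. For $u=Gf$, put
\[
f_1=P(\chi_0u)=\chi_0f-\chi_0Vu+[P,\chi_0]u.
\]
The last two terms are supported in a compact subset of $M\setminus Z_0$. H\"ormander's estimate for $P+V$ and Sobolev embedding show that $f_1$ is smooth, with $\|f_1\|_{C^{\ell_0}}\le C\|f\|_{C^{\ell_0+n+1}}$.

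The function $w=\chi_0u-P^{-1}f_1$ lies in $L^2$ and satisfies $Pw=0$. It is constant. Indeed, let $K^0_t$ be the semigroup without potential and let $g$ be smooth. Then $\langle w,K^0_tg\rangle$ does not depend on $t$, and $K_t^0g\to\int g\,d\mu$ in $L^2$ by the Poincar\'e inequality.

Thus $\|\chi_0u\|_p\le C\|f\|_{C^\ell}$ with $\ell=\ell_0+n+1$. This gives the claim for small $v$. For the remaining $v$, use the bound on $\|u\|_\infty$.
\end{proof}

\subsection{A measure that charges a small set}
The order of the following choices matters. Cover $Y^*$ by finitely many adapted charts. Take subordinate cut-offs, with values in $[0,1]$, whose sum is at least $1$ on $Y^*$. Choose $\delta\in(0,1)$ such that $\overline{\dim}(Y\cap U)<r+1-\delta$ for each of these charts. Put
\[
\rho_0=\rho(\gamma/2),\qquad\epsilon=\frac{p-\gamma}{2\ell}.
\]
Then choose exponents $q,q'$ with
\begin{equation}\label{eq:choice}
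\frac\gamma2<q<\gamma<q'<\frac{p+\gamma}2,\qquad q'-q<\frac{\epsilon\rho_0\delta}{2n}.
\end{equation}

Apply \eqref{eq:lower} with exponent $q'$. By the pigeonhole principle, we find one chart $U$, with cut-off $\chi$, and one of its $y$-coordinates, say $y_1$, with the following property. For arbitrarily large $R$ and suitable $(z_0,v_0)$,
\begin{equation}\label{eq:lower2}
\int_0^\infty\E_{z_0}\big[\chi(z_t);\ \tau\ge t,\ |dy_1(\pi^UJ_tv_0)|\ge R/C\big]\,dt\ge C^{-1}R^{-q'}.
\end{equation}
Now choose $\pi$ equal to $\pi^U$ near $\supp\chi$, and then $T$ and $V$ by Lemma \ref{lem:V}. The constants below may depend on all these choices, but not on $R,z_0,v_0$ or on the scale $h$.

Extend the map $z\mapsto\bar z=(x,y_1)\in\R^{r+1}$ from a neighborhood of $\supp\chi$ to a smooth map on $M$. Fix an even, nonnegative, nonzero function $\varphi\in C_c^\infty(\R\setminus\{0\})$, and let
\[
\Phi(a)=\int_0^\infty\varphi(s)(1-\cos sa)^N\,\frac{ds}s .
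\]
This function is bounded and Lipschitz, and $\Phi(a)\asymp\min(|a|,1)^{2N}$. Also $|\Phi'(a)|\le C|a|^{2N-1}$. It follows that
\begin{equation}\label{eq:Phi}
\Phi(a)\le C|a|^q,\qquad|\Phi(a)-\Phi(a')|\le C|a-a'|^{2\kappa}(|a|+|a'|)^{q-2\kappa}.
\end{equation}
Define a positive measure $\nu$ on $\R^{r+1}$ by
\[
\int g\,d\nu=\int\chi(z)\,\Phi\big(dy_1(v)/R\big)\,g(\bar z)\,d\mathbf m(z,v).
\]

Let $E\subset\R^{r+1}$ be the image of $Y^*\cap\supp\chi$ under $z\mapsto\bar z$. On $\{\tau\ge t\}$ we have $W_t=1$ and $z_t\in Y^*$. If in addition $z_t\in\supp\chi$, then $v_t=\pi^UJ_tv_0$. So \eqref{eq:moment} and \eqref{eq:lower2} give
\begin{equation}\label{eq:mass}
\nu(\R^{r+1})\le CR^{-q},\qquad\nu(E)\ge C^{-1}R^{-q'}.
\end{equation}
The next proposition limits how much $\nu$ can concentrate.

\begin{prp}[Smoothness of $\nu$]\label{prp:smooth}
Let $0<h\le1$. Let $g$ be a function on $\R^{r+1}$ with $|g|\le1$, whose Fourier transform is supported in $\{1/(2h)\le|\zeta|\le2/h\}$. Then
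\[
\Big|\int g\,d\nu\Big|\le C\big(h^{\rho_0}R^{-q}+h^{-\ell}R^{-p}\big).
\]
\end{prp}

Let $\eta$ be the component of $\zeta$ dual to $y_1$, and let $\bar X_j(z)\in\R^{r+1}$ be the image of $X_j(z)$. Since $U$ is adapted, there is $c_0>0$ such that
\begin{equation}\label{eq:cone}
\sum_j(\zeta\cdot\bar X_j(z))^2\ge c_0|\zeta|^2\qquad\text{for }|\eta|\le3c_0|\zeta|,\ z\in\supp\chi .
\end{equation}
A smooth conic partition of unity splits $g$ into two bounded pieces. One has spectrum in $|\eta|\ge c_0|\zeta|$, and the other in $|\eta|\le2c_0|\zeta|$. We treat them in turn. Each satisfies Bernstein's inequalities $|\nabla^jg|\le C_jh^{-j}$.

\subsection{Smoothness of $\nu$ I: transversal frequencies}
Suppose that $|\eta|\ge c_0|\zeta|$ on the spectrum of $g$. Let $g_s$ be obtained from $g$ by the Fourier multiplier $\varphi(s\eta)$. It vanishes unless $s\asymp h$, and $|\nabla^jg_s|\le C_jh^{-j}$. For $\eta\ne0$ we have $\int_0^\infty\varphi(s\eta)(1-\cos s\eta a)^N\,ds/s=\Phi(a)$. Hence
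\[
\Phi(a)\,g(x,y_1)=\int_{s\asymp h}\int g_s(x,y_1+\theta sa)\,d\psi(\theta)\,\frac{ds}s .
\]

Take $a=dy_1(v)/R$, and put $\lambda=s/R$ and $f_s(z)=\chi(z)g_s(\bar z)$. For $\mathbf m$-almost every $(z,v)$ with $z\in\supp\chi$, we have $dx(v)=0$. We apply Lemma \ref{lem:curve} twice, once to freeze $\chi$ and once to replace the geodesic by a coordinate line. This gives, $\mathbf m$-almost everywhere,
\[
\chi(z)\int g_s(x,y_1+\theta sa)\,d\psi(\theta)=D_{\lambda v}f_s(z)+O\big(\min(|\lambda v|^{q+\kappa}h^{-q},1)\big).
\]
When $|\lambda v|$ is not small, this holds simply because both sides are bounded.

Integrate against $\mathbf m$, and use \eqref{eq:min}, \eqref{eq:moment} and Proposition \ref{prp:transport}. Since $\lambda/h\asymp1/R$, we obtain
\[
\int g\,d\nu=\int_{s\asymp h}D_{\lambda v_0}Gf_s(z_0)\,\frac{ds}s+O(h^\rho R^{-q}).
\]
By Lemma \ref{lem:loss}, the integral on the right is $O(R^{-p}h^{-\ell})$. Since $\rho\ge\rho_0$, this is the required bound.

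\subsection{Smoothness of $\nu$ II: horizontal frequencies}
Suppose that $|\eta|\le2c_0|\zeta|$ on the spectrum of $g$. Put $s=h^{3/2}$ and $F(z,v)=\chi(z)\Phi(dy_1(\pi v)/R)$. We claim that, for every $(z,v)$,
\begin{equation}\label{eq:claim}
\big|\E_z\big[W_sF(z_s,J_sv)\,g(\bar z_s)\big]\big|\le Ch^{\rho}(|v|/R)^q .
\end{equation}

By \eqref{eq:Phi},
\[
|W_sF(z_s,J_sv)-F(z,v)|\le\cA s^\kappa(|v|/R)^q,\qquad F(z,v)\le C(|v|/R)^q.
\]
So it suffices to show that $\E_z[g(\bar z_s)]=O(h^{1/2})$ for $z\in\supp\chi$. The It\^o--Taylor expansion gives
\[
\bar z_s=\bar z+\sqrt2\sum_j\bar X_j(z)B^j_s+O(\cA s).
\]
Dropping the remainder changes the expectation by $O(s/h)=O(h^{1/2})$. The remaining Gaussian average acts on $g$ as the multiplier $\exp(-s\sum_j(\zeta\cdot\bar X_j(z))^2)$. By \eqref{eq:cone}, the expression in the exponent is at most $-ch^{-1/2}$ near the spectrum of $g$. After a smooth cut-off to this region and rescaling to unit frequency, the multiplier and all its derivatives are $O(h)$. Its convolution kernel therefore has $L^1$ norm $O(h)$. This proves \eqref{eq:claim}.

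Now write $t=iT+\sigma$, with $0<\sigma\le T$, in the definition of $\nu$. If $\sigma\ge s$, condition on the past up to time $t-s$, and apply \eqref{eq:claim} to the vector $J_{t-s}J_{iT}^{-1}v_{iT}$. By \eqref{eq:moment}, these times contribute $O(h^\rho R^{-q})$ in total. The times with $\sigma<s$ contribute $O(sR^{-q})$. The proof of Proposition \ref{prp:smooth} is complete.

\subsection{Proof of failure of regularity}
Let $h_2=R^{-\epsilon}$ and $h_1=h_2^{\delta/(2n)}$. The $h_2$-neighborhood of $E$ has volume $O(h_2^\delta)$. Convolve its indicator function with a nonnegative band-limited kernel at scale $h_2$, and multiply by a constant. We get a function $g\ge0$, with spectrum in $|\zeta|\le1/h_2$, such that
\[
g\ge1\text{ on }E,\qquad\|g\|_\infty\le C,\qquad\|g\|_{L^1}\le Ch_2^\delta .
\]
The part of $g$ with frequencies $|\zeta|\lesssim1/h_1$ is bounded by $Ch_1^{-n}h_2^\delta=Ch_2^{\delta/2}$. The rest is a sum of bounded Littlewood--Paley pieces at dyadic scales $h_2\lesssim h\lesssim h_1$. By \eqref{eq:mass} and Proposition \ref{prp:smooth},
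\begin{align*}
C^{-1}R^{-q'}\le\int g\,d\nu&\le C(h_2^{\delta/2}+h_1^{\rho_0})R^{-q}+Ch_2^{-\ell}R^{-p}\\
&\le CR^{-q-\epsilon\rho_0\delta/(2n)}+CR^{-(p+\gamma)/2}.
\end{align*}
For large $R$ this contradicts \eqref{eq:choice}.

So the smooth zero-average $f$ with $P^{-1}f\in C^p$ form a proper subspace. This subspace is the union of the sets $\{\|P^{-1}f\|_p\le i\}$, $i\in\mathbb N$. These are closed by the Arzel\`a--Ascoli theorem, and they have empty interior. Taking a sequence $p\downarrow\gamma$ proves Theorem \ref{thm:main}(i). \qed

\section{Characteristic submanifolds}\label{sec:sub}

\subsection{The holonomy criterion}
Let $\Sigma\subset M$ be a compact connected submanifold with boundary, of positive codimension. We assume that:
\begin{itemize}
\item $\cH_z=T_z\Sigma$ for all $z\in\Sigma$;
\item H\"ormander's condition holds on $U_0\setminus\Sigma$, for some neighborhood $U_0$ of $\Sigma$.
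\end{itemize}
Then $\Sigma$ is thin, and it is open and closed in $Z_0$.

Linearizing $X_j$ along $\Sigma$ gives a vector field $\mathfrak X_j$ on the normal bundle $N\Sigma$, whose flow is linear on the fibers. These are the model vector fields of \cite[Section 3]{Da26}. The model operator is $\mathfrak P=-\sum_j\mathfrak X_j^2-\sum_j(\operatorname{div}_\mu X_j)\mathfrak X_j$.

Consider a path in the interior of $\Sigma$ with velocity $\sum a_j(t)X_j$, where the control $a$ is piecewise continuous. The flow of $\sum a_j(t)\mathfrak X_j$ gives a linear map between the normal spaces at its endpoints. The maps obtained from loops at an interior point $o$ form the \emph{linear holonomy group} $\Gamma\subseteq GL(N_o\Sigma)$. It does not depend on $\mu$, and changing $o$ conjugates it.

\begin{thm}[Holonomy criterion]\label{thm:hol}
The critical exponent of $\Sigma$ is infinite if and only if all eigenvalues of all elements of $\Gamma$ have modulus one. If this condition fails, $P$ is not globally hypoelliptic. If it holds and $Z_0=\Sigma$, then $P$ is globally hypoelliptic and exactly regular.
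\end{thm}

\begin{proof}
By Theorem \ref{thm:main}, only the first sentence needs proof. Almost surely, $\tau$ is the hitting time of $\partial\Sigma$. Indeed, tangency keeps the path in $\Sigma$ until that time. At that time, a smooth extension of a boundary defining function has a nondegenerate martingale part along the path, so it takes both signs immediately. Up to time $\tau$, the map $H_t$ is the linear stochastic flow on $N\Sigma$ with generator $-\mathfrak P$.

Suppose that some $g\in\Gamma$ has an eigenvalue off the unit circle. Passing to $g^{-1}$ if necessary, choose $\lambda>1$ below the spectral radius of $g$ and different from the moduli of its eigenvalues. Split $N_o\Sigma$ into the spectral subspaces corresponding to moduli above and below $\lambda$. For suitable Euclidean norms on them, $Q(v)=|v_+|^2-|v_-|^2$ satisfies
\[
Q(gv)>\lambda^2Q(v)\qquad\forall v\ne0.
\]
Trivialize $N\Sigma$ near $o$. The inequality persists for the matrices in a neighborhood $\mathcal O$ of $g$.

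Let $\mathcal B$ be a small closed ball about $o$ in $\Sigma$. From any $z\in\mathcal B$, a short path to $o$ followed by the loop defining $g$ has holonomy in $\mathcal O$. Consider the event that the diffusion stays in the interior of $\Sigma$ up to time $1$, ends in the interior of $\mathcal B$, and has $H_1\in\mathcal O$. By the support theorem and lower semicontinuity, its probability is at least some $c>0$, uniformly for $z\in\mathcal B$. Following a vector with $Q(v)>0$, we get $m_p(i)\ge C_p^{-1}(c\lambda^p)^i$ for all $i\in\mathbb N$. So $\gamma<\infty$.

Conversely, suppose that all eigenvalues have modulus one. We use the structure of such groups (see \cite{CG}), whose proof is short. Take a composition series of the $\Gamma$-module $N_o\Sigma\otimes\mathbb C$. On each simple quotient, $\Gamma$ spans the full matrix algebra by Burnside's theorem, and its traces are bounded. Since the trace form is nondegenerate, $\Gamma$ acts there as a bounded group. It therefore preserves a Hermitian metric on the quotient.

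Transporting along paths gives a flag of subbundles over the interior of $\Sigma$, with metrics on the successive quotients. They are preserved by every $\mathfrak X_j$. A smooth right inverse of $a\mapsto\sum a_jX_j$ on $T\Sigma$ defines a connection, smooth up to $\partial\Sigma$, for which the flag and the metrics are parallel. So they extend smoothly to $\Sigma$.

Split the flag smoothly, write $v=\sum v_i$ with $v_1$ in the smallest subbundle, and put $|v|_e^2=\sum e^{-2i}|v_i|^2$ for $0<e<1$. In the variables $e^{-i}v_i$, each $\mathfrak X_j$ is a block diagonal field preserving the norm, plus a field that is $O(e)$ with all its derivatives. Hence
\[
\big|\mathfrak P\,|v|_e^p\big|\le C_p\,e\,|v|_e^p\qquad(v\ne0).
\]
It\^o's formula gives $\Lambda(p)\le C_pe$. Letting $e\to0$, we find $\Lambda(p)\le0$ for every $p$. By Lemma \ref{lem:gamma}, $\gamma=\infty$.
\end{proof}

Every finitely generated subgroup of $GL_d(\R)$ arises in this way. Take a flat bundle with this holonomy over a planar domain $\Sigma$, and embed a neighborhood of the zero section in a closed manifold. Extend the horizontal lifts of the two coordinate fields, and add vector fields that are flat on $\Sigma$ and span elsewhere. For example, the unbounded group generated by $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ gives a globally hypoelliptic operator. The group generated by this matrix and its transpose does not, although it preserves volume.

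\subsection{Hypersurfaces and worms}
If $\Sigma$ has codimension one, the criterion reads $\Gamma\subseteq\{\pm1\}$, and $\gamma$ is easy to compute. The operator
\[
a\longmapsto|v|^{-p}\,\mathfrak P\big(a(z)|v|^p\big)
\]
is elliptic on $\Sigma$. By the Feynman--Kac formula, $\E_z[\|H_t\|^p;\tau\ge t]$ is its Dirichlet semigroup applied to the constant $1$. So $-\Lambda(p)$ is its principal Dirichlet eigenvalue. If finite, $\gamma$ is therefore the unique $p>0$ for which $\mathfrak P(a|v|^p)=0$ has a solution $a$ that is positive in the interior and zero on $\partial\Sigma$.

Take $X_1=\partial_x$ and $X_2=a(x,t)\partial_t$ near a segment $\{|x|\le1,\ t=0\}$ on which $a$ vanishes, and suppose that $P$ is elliptic elsewhere. This is the geometry of \cite{Ch95}, where $\partial_ta$ is assumed nowhere zero on the segment. Theorem \ref{thm:hol} shows that $P$ is globally hypoelliptic if and only if $\partial_ta$ vanishes identically on the segment.

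For the worm sublaplacians of \cite[Section 4]{Da26}, with winding parameter $\alpha$ and interval $I$, the formula for $\mathfrak P$ given there reduces the equation to $a''+4\alpha^2p(p+1)a=0$ on an interval of length $|I|/2$. Hence
\[
\gamma=\frac12\Bigg(\sqrt{1+\frac{4\pi^2}{\alpha^2|I|^2}}-1\Bigg).
\]
This is the leading exponent found in \cite{Da26} for the model problem. It is thus also the exact H\"older threshold for the original operator with smooth data.

\subsection{A remark on thick loci}
We have not decided what happens at the endpoint $p=\gamma$, nor do we characterize global hypoellipticity without thinness. The first case left out is a locus of dimension $r+1$ foliated by $r$-dimensional leaves, such as an open Levi-flat piece of a real hypersurface. There the measure $\nu$ may be absolutely continuous, and our argument does not exclude cancellation between the contributions of different paths. Since the proof relies on positivity, we also make no claim about the $\bar\partial$-Neumann problem itself.

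\end{document}
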